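# Sharp global well-posedness for the 2D Yang–Mills equation in the temporal gauge

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Yang–Mills equation on $\mathbb R^{2+1}$ in the temporal gauge, with any compact gauge group, is globally well-posed for large data in $H^s\times H^{s-1}$, $\frac12<s<1$. The norm grows at most polynomially in time. For nonabelian Lie algebras, norm inflation occurs at every $s\le\frac12$, so the range is optimal. The main step is a null form estimate for the curvature on time intervals far longer than those of the local theory. We derive it from an interaction Morawetz functional, after assembling local Coulomb gauges into one symmetric hyperbolic system.

## 1. Introduction

We determine the Sobolev regularities below the energy at which the Yang–Mills equation (YM) in two space dimensions is globally well-posed (GWP) in the temporal gauge. Ginibre and Velo [7] proved global existence for regular data. For rough data, Pecher [13] proved local well-posedness in the Lorenz gauge for potentials in $H^s$, $s>\frac34$. We know of no published global result for infinite energy data. For the abelian analogue, the Maxwell–Klein–Gordon system, Czubak and Pikula [3] obtained local well-posedness for $s>\frac12$.

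More is known in 3D. Global regularity is due to Eardley and Moncrief [5], and GWP at finite energy to Klainerman and Machedon [10]. Local well-posedness holds for $s>\frac34$ by Tao [18] and Oh and Tataru [12]. Gavrus [6] proved GWP for $s>\frac56$, following work of Keel, Roy and Tao [9] on Maxwell–Klein–Gordon. Both [6] and [9] use the I-method [1], and both leave a gap between the local and global theories.

In this paper we show that in 2D there is no gap: GWP holds for all $\frac12<s<1$, and even local well-posedness fails for $s\le\frac12$.

The difficulty is the following. Rescale so that the energy below a large frequency $N$ is small. This energy must then be controlled for a time $T\approx N^{(1-s)/s}$, which approaches $N$ as $s\to\frac12$. A wave packet computation suggests that it can change by $N^{-3/4}$ in unit time, so adding up local estimates would only reach $s>\frac47$. We instead bound the null form of the curvature in $L^2_{t,x}$ over all of $[0,T]$ at once. The change in energy is then about $(T/N)^{1/2}$, which is exactly enough.

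The bound comes from an interaction functional, in the tradition of [2, 14]. Ifrim and Tataru [8] developed the strategy of bootstrapping energy and bilinear $L^2$ bounds together by such functionals. Physical space proofs of null form estimates were given in [11, 20]. As in [10, 6], we use the local Coulomb gauges of Uhlenbeck [19]. We keep them for the whole time interval and combine them by the standard embedding of a vector bundle into a trivial one. The errors from the cutoffs are then skew-symmetric, so their leading part does not accumulate.

### 1.1. The YM system and the main results

Let $G$ be a compact Lie group, realized by orthogonal matrices, and give its Lie algebra $\mathfrak g$ the trace inner product. For $A_\alpha:\mathbb R^{2+1}\to\mathfrak g$ put
$$\mathbf D_\alpha=\partial_\alpha+[A_\alpha,\cdot\,],\qquad F_{\alpha\beta}=\partial_\alpha A_\beta-\partial_\beta A_\alpha+[A_\alpha,A_\beta].$$
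The equation $\mathbf D^\alpha F_{\alpha\beta}=0$ is invariant under $A_\alpha\mapsto A^g_\alpha=gA_\alpha g^{-1}-\partial_\alpha g\,g^{-1}$.

In the temporal gauge $A_0=0$ we write $A=(A_1,A_2)$, $E=\partial_tA$, $B=F_{12}$ and $F=(E,B)$. Let $\mathbb P$ and $\mathbb Q$ be the projections onto divergence free and curl free fields. Then YM is the case $\rho=0$ of
$$\partial_t^2A_i=\mathbf D_jF_{ji}=\Delta(\mathbb PA)_i+\mathcal N_i(A),\tag{YM-1}$$
$$\operatorname{div}E+[A_j,E_j]=\rho,\tag{YM-2}$$
where
$$\mathcal N_i(A)=\partial_j[A_j,A_i]+[A_j,\partial_jA_i-\partial_iA_j]+[A_j,[A_j,A_i]].$$

**Theorem 1.1.** *Let $\frac12<s<1$, and let $(a,e)\in H^s\times H^{s-1}(\mathbb R^2)$ satisfy $\operatorname{div}e+[a_j,e_j]=0$.*

- ***(Global Existence)*** *There is a distributional solution $A\in C(\mathbb R;H^s)\cap C^1(\mathbb R;H^{s-1})$ of YM in the temporal gauge with $(A,E)(0)=(a,e)$. It is smooth if $a,e\in H^\infty$. For some $C=C(s,G)$,*
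$$\|A(t)\|_{H^s}+\|E(t)\|_{H^{s-1}}\le\big(2+|t|+\|a\|_{H^s}+\|e\|_{H^{s-1}}\big)^C.\tag{1.1}$$
- ***(Uniqueness)*** *For each $T>0$, it is the only solution with these data in the space $\mathcal S_T$ of Section 2.2, and likewise for negative times.*
- ***(Dependence on the Data)*** *For each $T>0$, the map $(a,e)\mapsto(A,E)\in C([-T,T];H^s\times H^{s-1})$ is Lipschitz on bounded sets of such data.*

**Theorem 1.2.** *Let $\mathfrak g$ be nonabelian, $s\le\frac12$ and $t_0>0$. There are $a^n\in C_c^\infty$ with $\|a^n\|_{H^s}\to0$ such that the smooth temporal gauge solutions with data $(a^n,0)$ satisfy $\|A^n(t_0)\|_{H^s}\to\infty$.*

*Remark 1.1.* At $s=\frac12$ the inflation occurs in $\operatorname{div}A$. We make no claim about this endpoint in other gauges.

*Remark 1.2.* The proofs allow a time-independent charge $\rho\in L^2$ in (YM-2). Its only purpose is to simplify approximation by smooth data.

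Section 2 collects notation and basic estimates. Section 3 constructs the local gauges. Section 4 contains the long time estimate. Theorems 1.1 and 1.2 are proved in Sections 5 and 6.

## 2. Preliminaries

### 2.1. Notation

Until Section 6 we fix $\frac12<s<1$ and set
$$\gamma=1-s,\qquad\delta=\tfrac14(2s-1),\qquad\epsilon=\delta/100.$$
The letters $\lambda,\mu,\nu,N$ denote dyadic numbers $\ge1$, and
$$\bar\lambda=\max(\lambda,N),\qquad m_\lambda=(\bar\lambda/N)^\gamma.$$
Implicit constants may depend on $s$ and $G$, but never on $N$. We often use that $m_\lambda$ is nondecreasing, while $m_\lambda/\lambda$ and $\lambda^{-1}\bar\lambda^{2\epsilon}m_\lambda^2$ decrease geometrically.

We write $D=-i\nabla$, $\hat\xi=\xi/|\xi|$, $\xi^\perp=(-\xi_2,\xi_1)$ and $\tau_hf=f(\cdot-h)$. The Littlewood–Paley pieces are $f_\lambda=P_\lambda f=p_\lambda(D)f$, where $p_\lambda$ is real and radial and $P_1$ contains all low frequencies. An *average of translates of mass $M$* is a convolution with a measure of total variation $\lesssim M$. Products of vector valued functions are tensor products unless another meaning is clear. This applies in particular to the null form
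$$Q(f,g)=\partial_1f\,\partial_2g-\partial_2f\,\partial_1g.$$
A *smooth solution* is a solution of (YM-1), (YM-2) in $C^\infty_tH^\infty_x$.

### 2.2. Function spaces

For the global argument we use the sum spaces
$$X^r=H^r+N^{-\gamma}H^{r-\gamma},\qquad Y^r=H^{r-\epsilon}+N^{-2\gamma}H^{r-2\gamma-\epsilon}.$$
Thus
$$\|f\|_{X^r}^2\simeq\sum_\lambda\lambda^{2r}m_\lambda^{-2}\|f_\lambda\|_2^2,\qquad\|f_\lambda\|_2\lesssim\lambda^{-r+\epsilon}m_\lambda^2\|f\|_{Y^r}.$$
On discs, all spaces are defined by restriction. Since $\gamma<\frac12$, the space $H^{-\gamma}$ of a disc is the dual of $H^\gamma$. We use freely that Sobolev norms, and hence these norms, are square summable over a lattice of overlapping discs.

For the local theory, $H^{r,b}$ has the norm $\|\langle\xi\rangle^r\langle|\xi_0|-|\xi|\rangle^b\hat u(\xi_0,\xi)\|_2$, and
$$\|u\|_{\mathcal H^{s,b}}=\|u\|_{H^{s,b}}+\|\partial_tu\|_{H^{s-1,b}}.$$
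A subscript $T$ means restriction to $[0,T]$. We fix $\frac12<b<b'<s$ with $b'$ sufficiently close to $\frac12$. Let
$$\|f\|_{Z^r_q}^2=\sum_\lambda\lambda^{2r}\|f_\lambda\|^2_{L^2_xL^q_t([0,T])}.$$
The space $\mathcal S_T$ consists of the $A$ with
$$\mathbb PA\in\mathcal H^{s,b}_T,\qquad\mathbb QA(0)\in H^s,\qquad\partial_t\mathbb QA\in C([0,T];L^2)\cap Z_1^s.$$
For such $A$ we have $\mathbb QA\in Z^s_\infty$ and $A\in C_tH^s\cap C^1_tH^{s-1}$.

### 2.3. Estimates used

Let $r_1,r_2\le1$ and $r_1+r_2>0$. The Sobolev product rule (see [4]) gives
$$H^{r_1}\cdot H^{r_2}\subset H^r\quad\text{for }r\le r_1+r_2-1,\tag{2.1}$$
where the inequality must be strict if $\max(r_1,r_2)=1$. Since $2\gamma<1$, it follows that
$$X^1\cdot X^1\subset Y^1,\qquad X^1\cdot X^0\subset Y^0.\tag{2.2}$$

If $g\in L^\infty$ and $\nabla g\in L^p+L^\infty$ with $p>2$, multiplication by $g$ is bounded on $L^2$ and $H^1$. It is therefore bounded on $H^r$ for $-\gamma\le r\le1$, both on $\mathbb R^2$ and on discs. We call this the *multiplier rule*.

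The next two estimates are proved in [3, §4.1.1 and §4.1.3], using [4]:
$$\||D|^{-1}Q(u,v)\|_{H^{s-1,b'-1}}+\|Q(u,|D|^{-1}v)\|_{H^{s-1,b'-1}}\lesssim\|u\|_{H^{s,b}}\|v\|_{H^{s,b}}.\tag{2.3}$$
By [16], there is $c>0$ such that for $T\le1$
$$\|u\|_{\mathcal H^{s,b}_T}\lesssim\|(u,\partial_tu)(0)\|_{H^s\times H^{s-1}}+T^c\|\Box u\|_{H_T^{s-1,b'-1}}.\tag{2.4}$$

Following Tao [18], we treat the curl free part with norms in which time is integrated first.

**Lemma 2.1.** *If $(r_1,r_2,r_3)$ is a permutation of $(s,s-1,1-s)$, then*
$$\Big|\int_0^T\!\!\int uvw\,dx\,dt\Big|\lesssim\|u\|_{H^{r_1,b}_T}\|v\|_{L^2_tH^{r_2}}\|w\|_{Z^{r_3}_\infty}.$$

*Proof.* If $u$ has spatial frequencies in a square of side $\sigma\ge1$, Plancherel in $t$ and Cauchy–Schwarz in $\xi$ give $\|u\|_{L^\infty_xL^2_t}\lesssim\sigma^{1/2}\|u\|_{H^{0,b}}$.

Now let $u$ be arbitrary, and let $R\subset\mathbb R^2_x$ be a square of side $1/\sigma$. Multiply $u$ by a weight adapted to $R$ with frequencies $\le\sigma$. Its pieces in frequency squares of side $\sigma$ remain almost orthogonal, so
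$$\|u\|_{L^2(\mathbb R\times R)}\lesssim\sigma^{-1/2}\|u\|_{H^{0,b}}.$$

Take dyadic pieces of $u,v,w$, let $\sigma$ be the lowest frequency, and tile the plane by such squares. The time norm of the lowest frequency factor is dominated by its convolution with a rapidly decaying kernel at scale $1/\sigma$. We may therefore put it in $L^\infty(R)$ at the cost of a factor $\sigma$. Hölder's inequality and summation over $R$ give the bound
$$\sigma^{1/2}\|u_{\lambda_1}\|_{H^{0,b}}\|v_{\lambda_2}\|_{L^2_{t,x}}\|w_{\lambda_3}\|_{L^2_xL^\infty_t}.$$
This can be summed because $r_1+r_2+r_3>\frac12$ and $r_i+r_j\ge0$ for $i\ne j$. ∎

## 3. Local gauges and elliptic estimates

In this section $A$ is a smooth solution with $\|\rho\|_2\le1$.

### 3.1. Solving for the gauge

Let $\mathbb D_k$ be the disc of radius 3 centered at $k\in\mathbb Z^2$, with outer normal $n$. On such a disc $\mathbb D$ we impose
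$$\operatorname{div}A^g=0,\qquad A^g\cdot n|_{\partial\mathbb D}=0,\qquad\int_{\mathbb D}A^g_0=0,\tag{3.1}$$
where $A_0^g=-\partial_tg\,g^{-1}$. The next lemma is the perturbative step of [19].

**Lemma 3.1.** *Let $A$ be smooth on $[t_0,t_1]\times\overline{\mathbb D}$, with $\sup_t\|A(t)\|_{L^4(\mathbb D)}$ sufficiently small. There is a smooth $g$ satisfying (3.1) and*
$$\|A^g(t)\|_4+\|\nabla g(t)\|_4\lesssim\|A(t)\|_4.$$
*If $A(t_0)$ satisfies the first two conditions in (3.1), then $g(t_0)=1$.*

*Proof.* The first two conditions say $\mathbb Q_{\mathbb D}A^g=0$, where $\mathbb Q_{\mathbb D}$ is the Helmholtz projection of $L^4(\mathbb D)$ onto gradients. The map $(\vartheta,A)\mapsto\mathbb Q_{\mathbb D}A^{\exp\vartheta}$ is smooth for mean zero $\vartheta\in W^{1,4}$ and $A\in L^4$. Its $\vartheta$-derivative at the origin is the isomorphism $-\nabla$. The implicit function theorem gives $g$, which is smooth by regularity for the Neumann problem.

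For the third condition, multiply $g$ on the left by $g_0(t)\in G$, where $g_0(t_0)=1$ and $g_0^{-1}\partial_tg_0$ is the mean of $A_0^g$. ∎

A family $(g_k)$ is *admissible* on $[0,T]$ if:

- each $g_k$ is smooth on $\overline{\mathbb D}_k$, and continuous and piecewise smooth in $t$;
- $A^k=A^{g_k}$ satisfies (3.1) and $\|A^k\|_{L^4(\mathbb D_k)}\le c_1$.

The small constant $c_1$ is fixed in Lemma 3.2. We write $O_k=\operatorname{Ad}g_k$ and $F^k=O_kF$. On $\mathbb D_k\cap\mathbb D_l$ we have
$$|\nabla(O_kO_l^{-1})|\lesssim|A^k|+|A^l|.\tag{3.2}$$

### 3.2. A global system for the curvature

Choose real cutoffs $\chi_k=\chi(\cdot-k)$, supported in $|x-k|<1$, with $\sum\chi_k^2=1$. Let $\tilde\chi_k=\tilde\chi(\cdot-k)$ equal 1 there and be supported in $|x-k|<2$.

Let $\mathfrak h$ be the orthogonal sum of copies of $\mathfrak g$ indexed by $(\mathbb Z/7)^2$, and let $\iota_k:\mathfrak g\to\mathfrak h$ be the inclusion of the summand $k$ mod 7. Distinct discs that meet correspond to different summands. Set
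$$\mathcal J=\sum_k\chi_k\iota_kO_k,\qquad\mathcal J_j=\sum_k\partial_j\chi_k\,\iota_kO_k,\qquad\mathbf F=(\mathbf E,\mathbf B)=\mathcal JF.$$
Then $\mathcal J^*\mathcal J=1$ and $\mathcal J_j^*\mathcal J=0$. With $\pi_k(Y)=\iota_k\operatorname{ad}(Y)\iota_k^*$, define skew-symmetric matrices
$$\Omega'_\alpha=\sum_k\tilde\chi_k\pi_k(A^k_\alpha),\qquad S_0=0,\qquad S_j=\mathcal J\mathcal J_j^*-\mathcal J_j\mathcal J^*,\qquad\Omega=\Omega'+S.$$
Since $S_j\mathcal J=-\mathcal J_j$, we have $(\partial_\alpha+\Omega_\alpha)\mathcal J=\mathcal J\mathbf D_\alpha$. So (YM-1) and the Bianchi identity become
$$\partial_t\mathbf F=(\nabla^\perp\mathbf B,\operatorname{curl}\mathbf E)+\Omega\circ\mathbf F,\tag{3.3}$$
where
$$\Omega\circ(\mathbf E,\mathbf B)=\big(\Omega^\perp\mathbf B-\Omega_0\mathbf E,\ \Omega_1\mathbf E_2-\Omega_2\mathbf E_1-\Omega_0\mathbf B\big).$$
The map $\mathbf F\mapsto\Omega\circ\mathbf F$ is pointwise skew-symmetric.

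Let $\ell(\mathbf E,\mathbf B)=\mathbf B+i|D|^{-1}\operatorname{curl}\mathbf E$. For $\lambda\ge2$ define the half waves and the transversal part by
$$u_\lambda=u_\lambda^+=\ell\mathbf F_\lambda,\qquad u_\lambda^-=\overline{u_\lambda},\qquad\mathbf F^{\rm t}_\lambda=(\mathbb P\mathbf E_\lambda,\mathbf B_\lambda)=\big(-\nabla^\perp|D|^{-1}\operatorname{Im}u_\lambda,\operatorname{Re}u_\lambda\big).$$
Put $u_1=0$, $\mathbf F_1^{\rm t}=0$ and $\mathbf F^{\rm r}_\lambda=\mathbf F_\lambda-\mathbf F_\lambda^{\rm t}$.

### 3.3. Estimates for $A^k$, $A_0^k$ and $\Omega$

All estimates here are at a fixed time.

**Lemma 3.2.** *If $c_1$ is small enough, then*
$$\sum_k\Big(\|F^k\|^2_{X^0(\mathbb D_k)}+\|A^k\|^2_{X^1(\mathbb D_k)}+\|A_0^k\|^2_{X^1(\mathbb D_k)}\Big)\lesssim\|\mathbf F\|_{X^0}^2.$$

*Proof.* We have $F^k=\sum_l\chi_lO_kO_l^{-1}\iota_l^*\mathbf F$. So (3.2) and the multiplier rule bound the first term.

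By (3.1), $A^k=\nabla^\perp\Delta_{\rm Dir}^{-1}(B^k-[A_1^k,A_2^k])$, and $\nabla A_0^k=-\mathbb Q_{\mathbb D_k}(E^k+[A^k,A_0^k])$. The Dirichlet and Neumann solution operators that produce $A^k$ and $A_0^k$ map $L^2\to H^1$ and $H^{-\gamma}\to H^{1-\gamma}$. For the Neumann operator, the second bound holds because its adjoint $-\nabla\Delta_{\rm Neu}^{-1}$ maps $(H^1)'\to L^2$ and $L^2\to H^1$. Therefore
$$\|A^k\|_{X^1}+\|A_0^k\|_{X^1}\lesssim\|F^k\|_{X^0}+c_1\big(\|A^k\|_4+\|A_0^k\|_4\big).$$
The last term is absorbed, since $X^1\subset H^s\subset L^4$. ∎

**Lemma 3.3.** *Suppose $\|\mathbf F\|_{X^0}\le1$. Then*
$$\Big\|\sum_k\tilde\chi_k\iota_kA_0^k\Big\|_{Y^2}\lesssim1,\qquad\|\mathbf F^{\rm r}_\mu\|_2\lesssim\mu^{-1+\epsilon}m_\mu^2.\tag{3.4}$$
*Moreover $\Omega_\mu=(0,\nabla^\perp\psi_\mu)+\Theta_\mu$ and $\Theta_\mu=\Theta_\mu'+S_\mu$. All terms are skew-symmetric and have frequency $\mu$, $\psi_1=0$, and*
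$$\|\Theta'_\mu\|_2\lesssim\mu^{-2+\epsilon}m_\mu^2,\qquad\|S_\mu\|_\infty+\|\nabla\psi_\mu\|_2\lesssim\mu^{-1+\epsilon}m_\mu.\tag{3.5}$$
*Finally, there is a field of linear maps $\Gamma$ with $\|\Gamma\|_\infty\lesssim1$ such that for $\mu\ge2$*
$$\|\nabla\psi_\mu-\Gamma_{\le\mu}\nabla\Delta^{-1}\mathbf B_\mu\|_2\lesssim\mu^{-2+\epsilon}m_\mu^2.\tag{3.6}$$

*Proof.* The Gauss law gives
$$\Delta A_0^k=[A_j^k,E_j^k]-O_k\rho-\partial_j[A_j^k,A_0^k],$$
$$\operatorname{div}\mathbf E=\sum_k\iota_k\big(\nabla\chi_k\cdot E^k+\chi_kO_k\rho-\chi_k[A_j^k,E_j^k]\big).$$
By Lemma 3.2 and (2.2), both $\Delta\sum_k\tilde\chi_k\iota_kA_0^k$ and $\operatorname{div}\mathbf E$ are bounded in $Y^0$. This proves (3.4).

Let $\Gamma v=\sum_k\tilde\chi_k\pi_k(O_k\mathcal J^*v)$. By (3.2),
$$|\nabla\Gamma|+|\nabla S|\lesssim1+\sum_k1_{\mathbb D_k}|A^k|.$$
The right side is bounded in $L^\infty+L^{2/\epsilon}+N^{-\gamma}L^{2/\gamma}$. Bernstein's inequality then gives
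$$\|\Gamma_\mu\|_\infty+\|S_\mu\|_\infty\lesssim\mu^{-1+\epsilon}m_\mu.$$

The spatial part of $\Omega'$ satisfies
$$\operatorname{div}\Omega'=\sum_k\pi_k(\nabla\tilde\chi_k\cdot A^k),\qquad\operatorname{curl}\Omega'-\Gamma\mathbf B=\sum_k\pi_k\big(\nabla^\perp\tilde\chi_k\cdot A^k-\tilde\chi_k[A_1^k,A_2^k]\big).$$
Both expressions are bounded in $Y^1$, and $\|\Omega'\|_2\lesssim1$. Put $\psi_\mu=\Delta^{-1}P_\mu(\Gamma\mathbf B)$ for $\mu\ge2$. Together with (3.4), this gives the bound on $\Theta_\mu'=\Omega'_\mu-(0,\nabla^\perp\psi_\mu)$.

The function in (3.6) equals
$$[\nabla\Delta^{-1}P_\mu,\Gamma_{\le\mu}]\mathbf B_{\le8\mu}+\sum_{\nu>\mu}\nabla\Delta^{-1}P_\mu(\Gamma_\nu\mathbf B_{\le8\nu}).$$
Its norm is $\lesssim\mu^{-2}\|\nabla\Gamma_{\le\mu}\|_\infty m_\mu+\mu^{-1}\sum_{\nu>\mu}\nu^{-1+\epsilon}m_\nu^2$. This proves (3.6), and with it the bound on $\nabla\psi_\mu$. ∎

Bernstein's inequality and (3.5) give $\|\Omega_\mu\|_\infty\lesssim\mu^\epsilon m_\mu$. For $f$ of frequency $\nu$ and $\sigma=\min(\lambda,\mu,\nu)$, they also give
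$$\|P_\lambda(\tau_h\Theta_\mu\,f)\|_2\lesssim\mu^{-1+\epsilon}m_\mu m_\sigma\|f\|_2,\tag{3.7}$$
$$\|P_\lambda(\tau_h\Omega_\mu\,f)\|_2+\|P_\lambda(\tau_h\nabla\psi_\mu\,f)\|_2\lesssim\sigma\mu^{-1+\epsilon}m_\mu\|f\|_2.\tag{3.8}$$
Both hold without $P_\lambda$ if we take $\sigma=\min(\mu,\nu)$.

## 4. The long time estimate

**Proposition 4.1.** *There are $c_0>0$, $N_0$ and $p\in(2,4]$ with the following property. Let $N\ge N_0$ and $T\le N^{1-\delta}$. Let $A$ be a smooth solution on $[0,T]$ with*
$$\|\rho\|_2\le1,\qquad\|A(0)\|_4+\|F(0)\|_{X^0}\le c_0.$$
*Then for $0\le t\le T$,*
$$\|A(t)\|_{L^2\cap L^p}+\|F(t)\|_{H^{-\gamma}}\lesssim1+T+\|A(0)\|_2.$$

### 4.1. Estimates needed

Suppose that an admissible family exists on $[0,T]$, with $T\le N^{1-\delta}$. All time norms are taken over this interval. Assume that, for all $h$, all $\mu\le\lambda$ and all choices of signs,
$$\|\mathbf F\|_{L^\infty_tX^0}\le1,\qquad\|Q(\tau_hu_\mu^\pm,u_\lambda^\pm)\|_{L^2_{t,x}}\le\mu\lambda\,\bar\mu^{\frac12+\epsilon}m_\mu m_\lambda.\tag{4.1}$$
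We will deduce
$$\|\mathbf F\|^2_{L^\infty_tX^0}\lesssim\|\mathbf F(0)\|_{X^0}^2+N^{-\delta/4},\tag{4.2}$$
$$\|Q(\tau_hu_\mu^\pm,u_\lambda^\pm)\|_{L^2_{t,x}}\lesssim\mu\lambda\,\bar\mu^{\frac12}(\log\bar\mu)\,m_\mu m_\lambda.\tag{4.3}$$
By (3.3), each $\mathbf F_\lambda$ is Lipschitz in time with values in $L^2$, which justifies the differentiations below. The length of the interval enters through
$$Tm_\lambda^2\le\bar\lambda^{1-\delta}.\tag{4.4}$$

We first record that, for all $\mu,\nu$ and $\sigma=\min(\mu,\nu)$,
$$\|Q(\tau_h\psi_\mu,u_\nu^\pm)\|_{L^1_tL^2_x}\lesssim\frac\nu\mu\,\bar\mu^\epsilon m_\mu m_\nu(T\bar\sigma)^{1/2}.\tag{4.5}$$
Indeed, $\Delta^{-1}\mathbf B_\mu$ is an average of translates of $u^\pm_\mu$ of mass $\mu^{-2}$. So the term $\Gamma_{\le\mu}\nabla\Delta^{-1}\mathbf B_\mu$ is handled by (4.1) and Hölder's inequality in time. By Bernstein's inequality, the error in (3.6) contributes $T\sigma\nu\mu^{-2+\epsilon}m_\mu^2m_\nu$. This is acceptable because $T\sigma m_\mu/\mu\le Tm_\sigma\le(T\bar\sigma)^{1/2}$.

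### 4.2. Modified energy: proof of estimate (4.2)

For $\nu\le\nu'$ and $\mu\lesssim\nu'$, we claim
$$\int_0^T|\langle\tau_{h'}\mathbf F_{\nu'},\tau_h\Omega_\mu\circ\mathbf F_\nu\rangle|\,dt\lesssim\mu^{-1}(\bar\nu')^{2\epsilon}m_\mu m_\nu m_{\nu'}(T\bar\nu)^{1/2}.\tag{4.6}$$
For $\Theta_\mu$ this follows from (3.7) and $Tm_\nu\le(T\bar\nu)^{1/2}$. For $\nabla^\perp\psi_\mu$ with at least one factor $\mathbf F^{\rm r}$, it follows in the same way from (3.8) and (3.4).

For two transversal fields $(\nabla^\perp\varphi',\mathbf B')$ and $(\nabla^\perp\varphi,\mathbf B)$, the pairing with $\nabla^\perp\psi$ equals
$$\langle\mathbf B',Q(\psi,\varphi)\rangle-\langle\mathbf B,Q(\psi,\varphi')\rangle.$$
The integral $\int f_1Q(f_2,f_3)$ is alternating in scalar functions $f_1,f_2,f_3$. We may therefore let $Q$ act on $\psi_\mu$ and the factor of frequency $\nu$. Then (4.5) gives (4.6).

Let $q$ be the symbol of $P_{\le N}^2$ if $\lambda=N$, and of $P_\lambda^2$ if $\lambda>N$. By (3.3) and skew-symmetry,
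$$\frac d{dt}\langle\mathbf F,q(D)\mathbf F\rangle=\sum_{\mu,\nu,\nu'}\langle\mathbf F_{\nu'},[q(D),\Omega_\mu\circ]\mathbf F_\nu\rangle.$$
The commutator has symbol $q(\xi+\eta)-q(\xi)$ with $|\eta|\le2\mu$. Hence it is an average of products of translates, of mass $\min(1,\mu/\lambda)$.

By symmetry we may take $\nu\le\nu'$. A term vanishes unless $\nu\lesssim\lambda\lesssim\nu'$ and the two largest of $\mu,\nu,\nu'$ are comparable. Summing (4.6) and using (4.4), we get
$$\int_0^T\Big|\frac d{dt}\langle\mathbf F,q(D)\mathbf F\rangle\Big|dt\lesssim\lambda^{-1+3\epsilon}m_\lambda^3(T\lambda)^{1/2}\lesssim\lambda^{-\delta/4}m_\lambda^2.$$
Dividing by $m_\lambda^2$ and summing over $\lambda\ge N$ proves (4.2).

### 4.3. Source terms for the half waves

Let $\theta$ be dyadic, with $\lambda^{-1}\le\theta\le10^{-2}$. Let $\omega$ range over a maximal $\theta$-separated subset of $S^1$. Take a partition of unity $c_\omega$ on $S^1$, smooth at scale $\theta$ and supported within $2\theta$ of $\omega$. Put
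$$p_{\lambda,\omega}(\xi)=p_\lambda(\xi)c_\omega(\hat\xi),\qquad u_{\lambda,\omega}=p_{\lambda,\omega}(D)\ell\mathbf F.$$
By (3.3),
$$(\partial_t+i|D|)u_{\lambda,\omega}=f_{\lambda,\omega}:=p_{\lambda,\omega}(D)\ell(\Omega\circ\mathbf F).$$

We consider real weights $\Phi_\omega(t,x)$ and $\phi_\omega(t,x)\ge0$ that satisfy, at each time,
$$|\Phi_\omega|\lesssim1,\qquad|\nabla\Phi_\omega|\le\phi_\omega^2\lesssim\lambda\theta,\qquad\phi_\omega(x)\le2\langle\lambda\theta(x-y)\rangle\phi_\omega(y).\tag{4.7}$$
These imply $|\Phi_\omega(x)-\Phi_\omega(y)|\le4|x-y|\langle\lambda\theta(x-y)\rangle^2\phi_\omega(x)\phi_\omega(y)$. Hence, for any kernel $K$,
$$\int|w|\,\big|[K*,\Phi_\omega]w\big|\,dx\le4\|\phi_\omega w\|_2^2\int|K(h)||h|\langle\lambda\theta h\rangle^2dh.\tag{4.8}$$

**Lemma 4.2.** *Assume (4.1) and (4.7), and let $J(t)^2=\sum_\omega\|\phi_\omega u_{\lambda,\omega}\|_2^2$. Then*
$$\int_0^T\Big|\sum_\omega\operatorname{Re}\langle\Phi_\omega u_{\lambda,\omega},f_{\lambda,\omega}\rangle\Big|dt\lesssim m_\lambda^2\frac{\bar\lambda}{\lambda\theta}+m_\lambda\Big(\frac{\theta\bar\lambda}\lambda\Big)^{1/2}\|J\|_{L^2_t}.$$

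*Proof.* Call a part of $f_{\lambda,\omega}$ *negligible* if its $L^1_t\ell^2_\omega L^2_x$ norm is $\lesssim m_\lambda\bar\lambda/(\lambda\theta)$. Such parts give the first term on the right. By (4.4), the second term covers any contribution that is bounded at each time by
$$\bar\lambda^{2\epsilon}m_\lambda^2(\theta/\lambda)^{1/2}J(t).\tag{4.9}$$

*Step 1: the remainder.* By (3.4) and (3.8),
$$\sum_{\mu,\nu}\|P_\lambda(\Omega_\mu\circ\mathbf F_\nu^{\rm r})\|_2\lesssim\lambda^{-1+2\epsilon}m_\lambda^3.$$
This is negligible by (4.4).

It remains to treat $\Omega_\mu\circ\mathbf F^{\rm t}_\nu$. Let $\eta$ and $\xi$ be the frequencies of the two factors, and let $\zeta=\xi+\eta$. Inserting the formula for $\mathbf F^{\rm t}_\nu$, we find that $u_\nu^\pm$ enters $f_{\lambda,\omega}$ with the symbol
$$-\tfrac12p_{\lambda,\omega}(\zeta)\big[(1\pm\hat\zeta\cdot\hat\xi)\,\Omega_0+(\hat\zeta\pm\hat\xi)_j\,\Omega_j\big].\tag{4.10}$$
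For the part $\nabla^\perp\psi_\mu$, this is the expression
$$\tfrac i2\,p_{\lambda,\omega}(D)\Big(|D|^{-1}Q(\psi_\mu,u_\nu^\pm)\pm Q(\psi_\mu,|D|^{-1}u_\nu^\pm)\Big).\tag{4.11}$$
If $\mu,\nu\lesssim\lambda$, then (3.7), (4.4) and (4.5) give
$$\|\tau_h\Theta_\mu\,u_\nu^\pm\|_{L^1_tL^2_x}+\nu^{-1}\|Q(\tau_h\psi_\mu,u_\nu^\pm)\|_{L^1_tL^2_x}\lesssim\mu^{-1}\bar\lambda^{1-\delta/4}m_\lambda.\tag{4.12}$$

*Step 2: $\nu\le8\lambda$ and $\mu>\lambda\theta$.* These terms are negligible by (4.12) and the finite overlap of the $p_{\lambda,\omega}$.

*Step 3: $\mu\le\lambda\theta$.* Here $\nu\simeq\lambda$. Let $r_j(\xi)$ be $\hat\xi_j$ times a smooth cutoff to $|\xi|\simeq\lambda$ that equals 1 on $\lambda/8\le|\xi|\le8\lambda$. With $\Omega^<=P_{\le\lambda\theta}\Omega$, define the skew-adjoint operator
$$H=-\Omega_0^<-\tfrac12\big(\Omega_j^<r_j(D)+r_j(D)\Omega_j^<\big).$$
Its contribution $\operatorname{Re}\langle\Phi_\omega u_{\lambda,\omega},Hu_{\lambda,\omega}\rangle$ involves only the commutators $[r_j(D),\Phi_\omega]$. By (4.8), the sum over $\omega$ is $\lesssim\lambda^{-1+\epsilon}m_\lambda J^2$. Since $J\lesssim(\lambda\theta)^{1/2}m_\lambda$, this is bounded by (4.9).

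Now subtract from (4.10) the symbol of $Hu_{\lambda,\omega}$, which acts only on $u^+$ and equals
$$-p_{\lambda,\omega}(\xi)\big[\Omega_0+\tfrac12(\hat\zeta+\hat\xi)_j\Omega_j\big].$$
What is left consists of the products $\Theta_\mu u_\nu^\pm$ and $\lambda^{-1}Q(\psi_\mu,u_\nu^\pm)$, modified by symbols $n_\omega(\zeta,\eta)$. Each $n_\omega$ vanishes at $\eta=0$, and its $\eta$-derivatives of order $k$ are $O((\lambda\theta)^{-k})$ in $\ell^2_\omega$. Expanding in a Fourier series on $|\eta|\le2\mu$ gives
$$n_\omega(\zeta,\eta)=\sum_{j\in\mathbb Z^2}n_{\omega,j}(\zeta)e^{ij\cdot\eta/\mu},\qquad\sup_\zeta\|n_{\omega,j}(\zeta)\|_{\ell^2_\omega}\lesssim\frac\mu{\lambda\theta}\langle j\rangle^{-3}.$$
By Plancherel and (4.12), these terms are negligible.

*Step 4: $\nu>8\lambda$.* Here $\mu\simeq\nu$. By (3.7), the terms with $\Theta_\mu$ sum to $O(T\lambda^{-1+\epsilon}m_\lambda^3)$ in $L^1_tL^2_x$, which is negligible.

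The terms (4.11) have the form
$$\lambda^{-1}K_\omega*Q(\psi_\mu,z)=-\lambda^{-1}\operatorname{curl}K_\omega*(\nabla\psi_\mu\,z).$$
Here $\|z\|_2\lesssim m_\mu$, $\|K_\omega\|_1\lesssim1$ and $|\hat K_\omega|\lesssim|p_{\lambda,\omega}|$. We integrate the curl by parts.

If the derivative falls on $\Phi_\omega$, we use (4.7) and Bernstein's inequality. The result is at most
$$(\lambda\theta)^{1/2}J\,\|\nabla\psi_\mu\,z\|_1\lesssim(\lambda\theta)^{1/2}J\,\mu^{-1+\epsilon}m_\mu^2.$$
Its sum over $\mu\gtrsim\lambda$ is bounded by (4.9).

If the derivative falls on $u_{\lambda,\omega}$, it forms a null form with $\psi_\mu$. The result is at most
$$\lambda^{-1}m_\mu\sum_\omega\int|K_\omega(h)|\,\|Q(\tau_h\psi_\mu,\overline{u_{\lambda,\omega}})\|_2\,dh.$$
Each $u_{\lambda,\omega}$ is an average of translates of $u_\lambda$ of mass 1, and there are $O(\theta^{-1})$ sectors. By (4.5), integrating in time and summing over $\mu$ gives
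$$\theta^{-1}m_\lambda(T\bar\lambda)^{1/2}\sum_{\mu\gtrsim\lambda}\mu^{-1}\bar\mu^\epsilon m_\mu^2\lesssim m_\lambda^2\frac{\bar\lambda}{\lambda\theta}.\qquad∎$$

### 4.4. Null forms: proof of estimate (4.3)

Let $L\ge10^3$ be an absolute constant, chosen below. If $\mu\le L$, then (4.3) follows from Bernstein's inequality and $T\le N$. So assume $L<\mu\le\lambda$.

For dyadic $\theta\in[\mu^{-1},2/L]$ put
$$w_\omega=u_{\lambda,\omega}/m_\lambda,\qquad v_{\omega'}=u_{\mu,\omega'}/m_\mu.$$
Write $\omega\sim\omega'$ if $L\theta/2\le|\omega-\omega'|\le5L\theta$. We claim that for any vectors $h_{\omega\omega'}$,
$$\Big\|\sum_{\omega\sim\omega'}\|w_\omega\,\tau_{h_{\omega\omega'}}v_{\omega'}\|_{L^2_x}\Big\|_{L^2_t}\lesssim\theta^{-1}\bar\mu^{1/2}.\tag{4.13}$$

*The functional.* For each pair let $\mathbf n=(\omega-\omega')/|\omega-\omega'|$, and define
$$\Psi(x,y)=\arctan\big(\mu\theta\,\mathbf n\cdot(x-y-h_{\omega\omega'})\big),\qquad\Psi'=\mathbf n\cdot\nabla_x\Psi>0.$$
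Set
$$M_{\omega\omega'}=\iint\Psi\,|w_\omega(x)|^2|v_{\omega'}(y)|^2dx\,dy,\qquad I_{\omega\omega'}=\iint\Psi'\,|w_\omega(x)|^2|v_{\omega'}(y)|^2dx\,dy.$$
We normalize by $d_{\omega\omega'}=\theta+\|w_\omega\|_2^2+\|v_{\omega'}\|_2^2$ and put
$$M=\sum_{\omega\sim\omega'}\frac{M_{\omega\omega'}}{d_{\omega\omega'}},\qquad I=\sum_{\omega\sim\omega'}\frac{I_{\omega\omega'}}{d_{\omega\omega'}}.$$
By (4.1), $|M|\lesssim\sum d_{\omega\omega'}\lesssim1$.

Since $|\omega'\cdot\mathbf n|=\frac12|\omega-\omega'|$, the frequencies of $v_{\omega'}$ satisfy $|\eta\cdot\mathbf n|\lesssim\mu\theta$ and $|\eta|\le2\mu$. A reproducing kernel for this rectangle and Cauchy–Schwarz give
$$|\tau_{h_{\omega\omega'}}v_{\omega'}(x)|^2\lesssim\mu\int\Psi'(x,y)|v_{\omega'}(y)|^2dy.$$
So the sum in (4.13) is $\lesssim\mu^{1/2}\sum I_{\omega\omega'}^{1/2}\lesssim(\mu I)^{1/2}$. It suffices to prove
$$\int_0^TI\,dt\lesssim\frac{\bar\mu}{\mu\theta^2}.\tag{4.14}$$

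*The free terms in $dM/dt$.* These leave $d_{\omega\omega'}$ unchanged. On $w_\omega$ write $-i|D|=-\omega\cdot\nabla-iq_\omega(D)$, where $q_\omega$ is $|\xi|-\omega\cdot\xi$ cut off to a slightly larger sector. Do the same for $v_{\omega'}$.

The two transport terms contribute exactly $|\omega-\omega'|I_{\omega\omega'}$ to $dM_{\omega\omega'}/dt$. The symbol $q_\omega$ has size $\lambda\theta^2$ and is smooth on a $\lambda\times\lambda\theta$ box. Its kernel therefore satisfies
$$\int|K(h)||h|\langle\lambda\theta h\rangle^2dh\le C\theta.$$
Apply (4.8) in $x$ for fixed $y$, and likewise in $y$ with $\mu$ in place of $\lambda$. The two $q$ terms are then bounded by $C\theta I_{\omega\omega'}$, with $C$ independent of $L$. We fix $L$ so large that the free terms contribute at least $\theta I$ to $dM/dt$.

*The source terms in $dM/dt$.* The sources of the $w_\omega$ contribute $2m_\lambda^{-2}\sum_\omega\operatorname{Re}\langle\Phi_\omega u_{\lambda,\omega},f_{\lambda,\omega}\rangle$, where
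$$\Phi_\omega(x)=\sum_{\omega'\sim\omega}\Big(\frac1{d_{\omega\omega'}}\int\Psi\,|v_{\omega'}(y)|^2dy-\frac{M_{\omega\omega'}}{d_{\omega\omega'}^2}\Big).$$
Conditions (4.7) hold with
$$\phi_\omega(x)^2=\sum_{\omega'\sim\omega}\frac1{d_{\omega\omega'}}\int\Psi'\,|v_{\omega'}(y)|^2dy,$$
and then $J^2=m_\lambda^2I$. The sources of the $v_{\omega'}$ have the same form, with $\mu$ in place of $\lambda$. Since $\bar\lambda/\lambda\le\bar\mu/\mu$, Lemma 4.2 yields
$$\theta\int_0^TI\,dt\lesssim1+\frac{\bar\mu}{\mu\theta}+\Big(\frac{\theta\bar\mu}\mu\int_0^TI\,dt\Big)^{1/2}.$$
This proves (4.14), and hence (4.13).

*Summation over angles.* Let $\eta$ and $\xi$ be the frequencies of $u_\mu$ and $u_\lambda$. Conjugating a factor changes only the sign of the symbol of $Q$. Decompose this symbol smoothly into pieces on which $L\theta\le|\hat\xi-\hat\eta|\le4L\theta$, and one piece on which $|\hat\xi-\hat\eta|\le2L/\mu$.

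The piece with parameter $\theta$ involves only pairs $\omega\sim\omega'$. On each such pair it has size $\mu\lambda\theta$ and is smooth at the scale of the two sectors. Expand it in a Fourier series. The coefficients decay rapidly, uniformly in the pair, and each mode translates the two factors. By (4.13), this piece contributes $O(\mu\lambda\bar\mu^{1/2}m_\mu m_\lambda)$.

For the last piece take $\theta=\mu^{-1}$ and all pairs with $|\omega-\omega'|\le5L\theta$. For these pairs (4.13) follows directly from Bernstein's inequality and $T\le\bar\mu$. There are $O(\log\mu)$ pieces, so (4.3) follows.

### 4.5. Proof of Proposition 4.1

Choose $t_*>0$ so that $\|A(t)-A(t')\|_4\le c_0$ whenever $|t-t'|\le t_*$. Lemma 3.1 gives an admissible family on $[0,t_*]$. By the multiplier rule, $\|\mathbf F(0)\|_{X^0}\lesssim c_0$.

Suppose the family has been constructed on $[0,T']$. The norms in (4.1) depend continuously on the endpoint of the time interval. For the second norm, divided by its bound, the continuity is uniform in $\mu,\lambda,h$, because
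$$\|Q(\tau_hu^\pm_\mu,u^\pm_\lambda)\|_{L^2_x}\lesssim\mu\lambda\|F\|_4^2.$$
For $c_0$ small and $N$ large, (4.2) and (4.3) improve (4.1) by a factor 2. So (4.1) and (4.2) hold on $[0,T']$.

Lemma 3.2 now gives $\|A^k(T')\|_4\lesssim c_0+N^{-\delta/8}\ll c_1$. We apply Lemma 3.1 to $A$ transformed by the time-independent gauge $g_k(T')$. This extends the family by a further time $t_*$. After finitely many steps we reach $T$.

It remains to return to the temporal gauge. We have
$$\partial_t(g_k^{-1}\nabla g_k)=-g_k^{-1}(\nabla A_0^k)g_k,\qquad A=g_k^{-1}A^kg_k+g_k^{-1}\nabla g_k.$$
Hence on the support of $\chi_k$,
$$|A(t)|+|\nabla g_k(t)|\lesssim|A(0)|+|A^k(0)|+|A^k(t)|+\int_0^t|\nabla A_0^k|\,dt'.$$
Since $2-2\gamma-\epsilon>1$, we have $Y^2\subset H^1\cap W^{1,p}$ for some $p\in(2,4]$. By Lemma 3.2 and (3.4), both $\|A(t)\|_{L^2\cap L^p}$ and $\|\nabla\mathcal J\|_{L^p+L^\infty}$ are $\lesssim1+T+\|A(0)\|_2$. The multiplier rule, applied to $F=\mathcal J^*\mathbf F$, finishes the proof. ∎

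## 5. Proof of Theorem 1.1

### 5.1. The local theory

**Proposition 5.1.** *Let $\rho=\operatorname{div}e+[a_j,e_j]$ and $\|a\|_{H^s}+\|e\|_{H^{s-1}}+\|\rho\|_2\le K$, with $K\ge2$. For $T=K^{-C}$, the system (YM-1), (YM-2) has a unique solution in $\mathcal S_T$ with data $(a,e)$. It has norm $\lesssim K^2$ and is Lipschitz in $(a,e,\rho)$. Data in $H^\infty$ give smooth solutions, and they are dense with respect to these three norms.*

*Proof. Iteration.* Write $A=U+V$ with $U=\mathbb PA$ and $V=\mathbb Qa+\int_0^tW$. For large $R$ let $\mathcal K_AX=\nabla\Delta^{-1}P_{>R}[A_j,X_j]$. Every solution satisfies
$$(\partial_t^2-\Delta)U=\mathbb P\mathcal N(A),\qquad(U,\partial_tU)(0)=(\mathbb Pa,\mathbb Pe),\tag{5.1}$$
$$W=-\mathcal K_A\partial_tA+\nabla\Delta^{-1}P_{>R}\,\rho+P_{\le R}\mathbb Q\Big(e+\int_0^t\mathcal N(A)\,dt'\Big).\tag{5.2}$$
We solve this system for $(U,W)\in\mathcal H_T^{s,b}\times(C_tL^2\cap Z_1^s)$. By (2.1),
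$$\|\mathbb Qe\|_2\lesssim K^2,\qquad\|\mathcal K_AX\|_2\lesssim R^{1-2s}\|A\|_{H^s}\|X\|_{H^{s-1}}.\tag{5.3}$$

Each term of $\mathbb P\mathcal N(A)$ is a bounded multilinear map into $H_T^{s-1,b'-1}$:

- The terms quadratic in $U$ are $2\mathbb P[U_j,\partial_jU]-\mathbb P[U_j,\nabla U_j]$. Since $\operatorname{div}U=0$ and $\operatorname{curl}[U_j,\nabla U_j]=2[\partial_1U_j,\partial_2U_j]$, they are covered by (2.3).
- The terms $V\nabla U$ and $U\nabla V$ lie in $L^2_tH^{s-1}$, by Lemma 2.1 and $V\in Z_\infty^s$.
- The only term quadratic in $V$ is $\partial_j[V_j,V_i]$. Extend $f=[V_j,V_i]$ constantly in time and cut it off at unit scale. By (2.1), $f\in L^2_tH^{2s-1}$ and $\partial_tf\in L^2_tH^{s-1}$. The first bound handles $|\xi_0|\le|\xi|/2$, because $b'<s$. The second handles the remaining frequencies.
- The cubic term lies in $L^\infty_tH^{3s-2}\subset L^\infty_tH^{s-1}$, by (2.1).

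We turn to (5.2). By Lemma 2.1 and duality, $[U_j,\partial_tA_j]$ and $[V_j,\partial_tU_j]$ lie in $Z_1^{s-1}$, with a factor $T^{1/2}$. By (2.1), $[V_j,W_j]\in L^\infty_tH^{s-1}$, so it lies in $Z_1^{s-1}$ with a factor $T$. Also $\mathcal N(A)\in C_tH^{2s-2}$.

Together with (2.4) and (5.3), this shows that the iteration map is a constant of size $O(K^2)+C_RTK^2$ plus multilinear terms of norm $O(R^{1-2s})+C_RT^c$. Here $C_R$ is a power of $R$. Taking first $R$ and then $T^{-1}$ to be large powers of $K$, we obtain a contraction and Lipschitz dependence. The argument works in any larger ball for a shorter time, which gives uniqueness.

*Smooth data.* The fixed point depends analytically on $(a,\mathbb Pe,\mathbb Qe,\rho)$ and commutes with translations. So $H^\infty$ data give a fixed point that is smooth in $x$. By (5.3), $1+\mathcal K_A$ is invertible on $L^2$ and on $H^{s-1}$. Hence (5.2) shows that $W\in C^1_tL^2$.

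At $t=0$, (5.2) says $(1+\mathcal K_a)(\partial_tA(0)-e)=0$, so the data are attained. Next differentiate (5.2) in time, and use (5.1) and $\mathbf D_i\mathbf D_jF_{ji}=0$. We find that $1+\mathcal K_A$ annihilates $\partial_t^2A_i-\mathbf D_jF_{ji}$. Thus (YM-1) holds, and it propagates (YM-2).

*Density.* Put
$$a^n=P_{\le n}a,\qquad e^n=(1+\mathcal K_{a^n})^{-1}P_{\le n}(1+\mathcal K_a)e.$$
These converge to $(a,e)$. They lie in $H^\infty$ because $\mathcal K_{a^n}$ gains a derivative. Taking the divergence shows that their charge is
$$\rho^n=P_{\le n}\rho+P_{\le R}\big([a^n_j,e^n_j]-P_{\le n}[a_j,e_j]\big),$$
which tends to $\rho$ in $L^2$. Passing to the limit, the fixed point solves (YM-1), (YM-2) for rough data as well. ∎

### 5.2. Recovering the $H^s$ norm

**Lemma 5.2.** *Let $2<p\le4$ and $K\ge2$. Suppose that $a,e\in H^\infty$ and their curvature $F$ satisfy $\|a\|_{L^2\cap L^p}+\|F\|_{H^{s-1}}\le K$. Then there is $g:\mathbb R^2\to G$ with $g-1\in H^\infty$ and*
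$$\|\nabla g\|_p+\|a^g\|_{H^s}+\|geg^{-1}\|_{H^{s-1}}\le K^C.$$

*Proof.* For $|\vartheta|\le1$ we have $a^{\exp\vartheta}=a-\nabla\vartheta+\mathcal R(\vartheta)$, where $|\mathcal R|\lesssim|\vartheta|(|a|+|\nabla\vartheta|)$, with the corresponding bound for differences. We solve
$$X=a+\mathcal R(\vartheta),\qquad\vartheta=(\Delta-R^2)^{-1}\operatorname{div}X.$$
We have $\|\nabla\vartheta\|_{L^2\cap L^p}\lesssim\|X\|_{L^2\cap L^p}$ and $\|\vartheta\|_\infty\lesssim R^{2/p-1}\|X\|_p$. So this is a contraction in $L^2\cap L^p$ when $R$ is a large power of $K$. Translation invariance gives $\vartheta\in H^\infty$.

Let $g=\exp\vartheta$. Then $\|a^g\|_{L^2\cap L^p}\lesssim K$ and $\operatorname{div}a^g=-R^2\vartheta$. The multiplier rule bounds $gFg^{-1}$ in $H^{s-1}$. Using $\operatorname{curl}a^g=gBg^{-1}-[a_1^g,a_2^g]$ and Sobolev embedding, we obtain
$$\|a^g\|_{H^s}\lesssim K^C+\|a^g\|_p\|a^g\|_q,\qquad\frac1q=1-\frac s2-\frac1p.$$
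Here $2\le q<2/(1-s)$. Interpolating between $L^2$ and $H^s$ and using Young's inequality, we absorb the last term. ∎

### 5.3. The global bound

Let $A$ be a smooth solution on $[0,T]$ with $\|\rho\|_2\le1$, and put $K=2+T+\|a\|_{H^s}+\|e\|_{H^{s-1}}$. Rescale by
$$\tilde A(t,x)=\kappa^{-1}A(t/\kappa,x/\kappa),\qquad\kappa=N^{1-2\delta}.$$
This preserves $\|a\|_2$ and decreases $\|\rho\|_2$. Moreover,
$$\|\tilde A(0)\|_4\lesssim\kappa^{-1/2}K,\qquad\|\tilde F(0)\|_{X^0}\lesssim\kappa^{-1}(N\kappa)^\gamma\|F(0)\|_{H^{-\gamma}}\lesssim N^{-2\delta}K^2.$$
If $N$ is a large power of $K$, then also $\kappa T\le N^{1-\delta}$, and Proposition 4.1 applies. Undoing the scaling gives
$$\|A(t)\|_{L^2\cap L^p}+\|F(t)\|_{H^{s-1}}\le K^C,\qquad0\le t\le T.$$

For any $t_0\in[0,T]$, apply Lemma 5.2 at time $t_0$, and then Proposition 5.1 to $A^g$. We get $\|A^g(t)\|_{H^s}\le K^C$ for $t_0\le t\le\min(T,t_0+K^{-C})$. Since $g$ does not depend on time,
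$$A(t)-A(t_0)=g^{-1}\big(A^g(t)-A^g(t_0)\big)g.$$
By the multiplier rule, this difference has $H^s$ norm at most $K^C$. Adding at most $K^C$ such increments proves (1.1) for smooth solutions.

Finally, take data as in Theorem 1.1, and let $[0,T^*)$ be the maximal interval given by Proposition 5.1. On each compact subinterval, the solution is a limit of smooth solutions with $\|\rho^n\|_2\to0$. Hence it satisfies (1.1), and so $T^*=\infty$. Uniqueness, Lipschitz dependence and persistence of smoothness follow by iterating Proposition 5.1. Negative times follow by reflection. ∎

## 6. Proof of Theorem 1.2

We use the low frequency current created by a fast oscillation. For Maxwell–Klein–Gordon this backreaction is studied in [15]. Concentration of charge is also the source of ill-posedness for Maxwell–Dirac in [17].

### 6.1. An approximate solution

Since $\mathfrak g$ is nonabelian, it contains $\mathfrak{su}(2)$. Identify this subalgebra with $\mathbb R\mathbf k\oplus\mathbb C$, where $[\mathbf k,z]=iz$ and $[z,w]=\operatorname{Im}(\bar zw)\mathbf k$.

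Fix a real $\phi\in C_c^\infty$, and let $n_\pm=\phi(x_1\mp t,x_2)^2$. Let the real vector field $\beta$ solve, with zero data,
$$\partial_t^2\beta=\Delta\mathbb P\beta-(n_++n_-,\,0).$$
Then
$$\partial_t\operatorname{div}\beta=n_+-n_-.\tag{6.1}$$
Put $\nabla_j=\partial_j+i\beta_j$, and solve $(\partial_t\pm\nabla_1)\phi_\pm=0$ with $\phi_\pm(0)=\phi$. Then $|\phi_\pm|^2=n_\pm$. With $e_\pm=e^{i\lambda(x_1\mp t)}$, define
$$z_1=i\lambda^{-3/2}\sum_\pm(\nabla_2\phi_\pm)e_\pm,\qquad z_2=\lambda^{-1/2}\sum_\pm\phi_\pm e_\pm,$$
$$\tilde\beta=\Big(\tfrac1{2\lambda^2}\operatorname{Re}\big(\bar\phi_+\phi_-e^{2i\lambda t}\big),\,0\Big),\qquad A^{\rm app}=(\beta+\tilde\beta)\mathbf k+z.$$

Insert $A^{\rm app}$ into YM. In the $\mathbb C$ components, the terms of order $\lambda^{3/2}$ cancel because the phases are null. Those of order $\lambda^{1/2}$ cancel by the transport equations and the choice of $z_1$. What remains is $\lambda^{-1/2}e^{i\lambda x_1}$ times a function bounded in $H^\infty$.

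In the $\mathbf k$ components, the nonlinear terms of order 1 are
$$\operatorname{Im}(\bar z_2\partial_1z_2)=n_++n_-+2\operatorname{Re}\big(\bar\phi_+\phi_-e^{2i\lambda t}\big)+O(\lambda^{-1}),$$
$$\operatorname{Im}(\bar z_2\partial_tz_2)=n_--n_++O(\lambda^{-1}).$$
These are balanced by $\beta$ and $\tilde\beta$, leaving $O(\lambda^{-1})$ in $H^\infty$.

Let $\|f\|_{\mathcal A^r}=\|\langle\xi\rangle^r\hat f\|_1$. On $[0,t_0]$, the pair $(A^{\rm app},\partial_tA^{\rm app})$ is bounded in $\mathcal A^{1/2}\times\mathcal A^{-1/2}$, uniformly in $\lambda$. It solves both equations up to $O(\lambda^{-1})$ in $\mathcal A^{-1/2}$.

### 6.2. Stability and norm inflation

Let $A^\lambda$ be the smooth solution with data
$$a^\lambda=(0,\,2\lambda^{-1/2}\phi\,e^{i\lambda x_1}),\qquad e=0.$$
Put $d=A^\lambda-A^{\rm app}$ and $y=\|d\|_{\mathcal A^{1/2}}+\|\partial_td\|_{\mathcal A^{-1/2}}$. Then $y(0)=O(\lambda^{-1})$.

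Peetre's inequality gives $\mathcal A^{1/2}\cdot\mathcal A^{\pm1/2}\subset\mathcal A^{\pm1/2}$. So as long as $y\le1$,
$$\|\partial_t^2d-\Delta\mathbb Pd\|_{\mathcal A^{-1/2}}+\|\partial_t\operatorname{div}d\|_{\mathcal A^{-1/2}}\lesssim_{\phi,t_0}y+\lambda^{-1}.$$
After integration in time, the first term controls $\mathbb Pd$ in $\mathcal A^{1/2}$ and $d,\partial_td$ in $\mathcal A^{-1/2}$. The second controls $\operatorname{div}d$ in $\mathcal A^{-1/2}$. Thus $y(t)\lesssim\lambda^{-1}+\int_0^ty$, and Gronwall's inequality gives $y=O(\lambda^{-1})$ on $[0,t_0]$.

It follows that $A^\lambda(t_0)\to\beta(t_0)\mathbf k$ in distributions. Hence
$$\liminf_{\lambda\to\infty}\|A^\lambda(t_0)\|_{H^s}\gtrsim\|\beta(t_0)\|_{H^s},$$
while $\|a^\lambda\|_{H^s}\lesssim\lambda^{s-1/2}\|\phi\|_2$ for large $\lambda$.

Fix $c>0$, and let $\phi^2$ concentrate at the origin with $\|\phi\|_2^2=c$. By (6.1), $\operatorname{div}\beta(t_0)$ converges in distributions to
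$$c\,\operatorname{sgn}(x_1)\,1_{|x_1|<t_0}\,\delta_0(x_2).$$
The Fourier transform of this measure is nonzero and independent of $\xi_2$, so the measure is not in $H^{-1/2}$. Therefore $\|\beta(t_0)\|_{H^{1/2}}\to\infty$. Since $c$ is arbitrarily small, this proves the theorem for $s=\frac12$.

For $s<\frac12$, take any $\phi$ with $\beta(t_0)\ne0$, multiply it by a large constant, and let $\lambda\to\infty$. ∎
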